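\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[algoruled,vlined,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Otilde}{\widetilde{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\suf}{suf}

\title{Faster $k$ Shortest Simple Paths by\\ Fault-Tolerant Indexing of Detours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the search for alternative routes in a network with $n$ nodes, $m$ links, and integer link lengths. The task is to list the $k$ shortest simple paths between two given nodes. The classical bounds are $\Otilde(kmn)$ for directed networks (Yen, 1971) and $\Otilde(km)$ for undirected ones (Katoh, Ibaraki, and Mine, 1982). We improve both by polynomial factors.
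\begin{itemize}
\item \emph{Directed networks:} a randomized algorithm with running time $\Otilde(mn+km\sqrt n)$. The first $\sqrt n$ paths together cost as much as a single one does in Yen's algorithm.
\item \emph{Undirected networks:} a deterministic algorithm with running time $\Otilde(m+kn)$. This is optimal up to logarithmic factors when the paths are written out.
\end{itemize}
The directed result rests on a new fault-tolerant data structure. After $\Otilde(mn)$ preprocessing, it finds second shortest simple paths in time $\Otilde(m\sqrt n)$ under any number of node failures. Each failure or recovery takes $\Otilde(m\sqrt n)$ amortized time.
\end{abstract}

\begin{table}[t]
\centering\small
\begin{tabular}{ccccc}
\textbf{Network} & \textbf{Time} & \textbf{Lengths} & \textbf{Randomization} & \textbf{Reference}\\
\hline\\[-8pt]
directed & $\Otilde(kmn)$ & real & deterministic & \cite{Yen,Lawler}\\
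directed & $O(k\,T_{\mathrm{APSP}})$ & real & deterministic & \cite{GL}\\
directed & $\Otilde(km\sqrt n)$ & unit & randomized & \cite{RZ}\\
directed & $\Otilde(mn+km\sqrt n)$ & integer & randomized & Theorem~\ref{thm:directed}\\[.4em]
undirected & $\Otilde(km)$ & real & deterministic & \cite{KIM}\\
undirected & $\Otilde(m+kn)$ & integer & deterministic & Theorem~\ref{thm:undirected}
\end{tabular}
\caption{Comparison of exact algorithms for $k$ shortest simple paths. $T_{\mathrm{APSP}}$ is the time to compute all-pairs shortest paths.}
\label{tab:results}
\end{table}

\section{Introduction}

When the best route through a network becomes unusable, one has to find the next best. Fault-tolerant data structures prepare for this in advance, so that the search does not start over after every failure. One of the oldest problems of this kind asks for a whole ranked list of alternatives. We consider it together with the data structure problem that lies behind it.
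\begin{itemize}
\item \textsc{Fault-Tolerant Detour}: Given a set $F$ of failed nodes and a shortest path $P$ in $G-F$, where does a short alternative first leave $P$?
\item \textsc{$k$ Shortest Simple Paths}: Given $s\ne t$, list the $k$ shortest simple $s$-$t$ paths of $G$, or all of them if there are fewer.
\end{itemize}
Throughout, $G=(V,E)$ is a simple network with $n$ nodes, $m\ge n-1$ links, and integer lengths $\ell(e)\in[0,W]$, where $W\ge1$. Paths are simple, whereas walks may repeat nodes. A path \emph{leaves} $P$ at $z$ if it agrees with $P$ up to $z$ and then takes a different link.\footnote{Let $N\ge nW$ bound the number of operations on the data structure. For listing paths, $N=\Theta(nkW)$. The $\Otilde$-notation hides factors polylogarithmic in $N$, and machine words have $\Theta(\log N)$ bits. \emph{With high probability} (w.h.p.) means with probability at least $1-N^{-c}$ for any prescribed constant $c$.}

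\paragraph{Detours Under Failures.}
Weimann and Yuster~\cite{WY} prepare for $f$ failures with a family of subnetworks that covers all replacement paths of at most $L$ links. Bil\`o, Choudhary, Cohen, Friedrich, and Schirneck~\cite{BCCFS} showed how to index such a family for $f=o(\log L)$, so that the subnetworks relevant to a query are found quickly. The optimal size of the family is now known to be about $\binom{L+f}{f}$ for $f=O(L)$~\cite{BCCS}. Subnetworks therefore cannot help when both parameters are polynomial in $n$, which is the situation that arises when paths are listed.

We index individual detours instead. They are chosen so that no node lies on too many of them, and the index is repaired after each failure.

\begin{theorem}
\label{thm:oracle}
Let $G$ be directed. There is a randomized data structure with preprocessing time $\Otilde(mn)$ that maintains a set $F\subseteq V$ of unrestricted size, initially empty, under the following operations. The answers and time bounds hold w.h.p.
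\begin{enumerate}[(i)]
\item Inserting a node into $F$ or removing one takes amortized time $\Otilde(m\sqrt n)$.
\item A query consists of a shortest $s$-$t$ path $P$ in $G-F$ and a bound $\Lambda$. In time $\Otilde(m\sqrt n)$, it returns the first node at which an $s$-$t$ path of $G-F$ of length at most $\Lambda$ leaves $P$, if there is one. It also returns the length of a second shortest $s$-$t$ path in $G-F$.
\end{enumerate}
\end{theorem}

\paragraph{On $k$ Shortest Simple Paths.}
If nodes may repeat, Eppstein~\cite{Eppstein} finds the $k$ shortest walks in time $O(m+n\log n+k)$. Simple paths are much harder. Yen~\cite{Yen} and Lawler~\cite{Lawler} use up to $n$ shortest path computations for each path. Gotthilf and Lewenstein~\cite{GL} replace them by one all-pairs computation. Faster algorithms are known for unit lengths~\cite{RZ}, for small lengths via matrix multiplication~\cite{VW}, and for approximate answers~\cite{Bernstein}. See Table~\ref{tab:results}.

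For general lengths, the case $k=2$ is already equivalent to all-pairs shortest paths under subcubic reductions~\cite{VWW}. This explains why such a computation is needed once. To our knowledge, every previous exact algorithm pays that price for \emph{each} path. We show that this is unnecessary.

\begin{theorem}
\label{thm:directed}
In a directed network, the $k$ shortest simple $s$-$t$ paths can be listed w.h.p.\ in time $\Otilde(mn+km\sqrt n)$.
\end{theorem}

For $k\le\sqrt n$, the time is $\Otilde(mn)$. For larger $k$, it is a factor $\sqrt n$ below Yen's bound and matches the bound of Roditty and Zwick~\cite{RZ} for unit lengths. Johnson's reweighting extends the theorem to lengths in $[-W,W]$ without negative cycles.

For undirected networks, the best bound we know of is $O(k(m+n\log n))$, by Katoh, Ibaraki, and Mine~\cite{KIM}. A separate, shorter argument reduces this to the worst-case size of the input plus the output.

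\begin{theorem}
\label{thm:undirected}
In an undirected network, the $k$ shortest simple $s$-$t$ paths can be listed deterministically in time $\Otilde(m+kn)$.
\end{theorem}

\paragraph{Related Techniques.}
Limiting the congestion of stored paths is an idea from dynamic shortest paths~\cite{ACK,PGWN,Mao}. Those works remove congested nodes. We instead double their weights, in the manner of Clarkson~\cite{Clarkson}, and bound the weight of each stored walk. The reduction to second shortest paths and the distinction between short and long detours follow Roditty and Zwick~\cite{RZ}. Paths with distinct first links were used by Agarwal and Ramachandran~\cite{AR}. The rebuilding schedule is that of Bentley and Saxe~\cite{BS}. Theorem~\ref{thm:undirected} combines a result of Suurballe and Tarjan~\cite{ST} with the binary partition method for listing paths, see~\cite{Birmele}.

\paragraph{Outline.}
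The next section constructs the index and proves Theorem~\ref{thm:oracle}. Section~\ref{sec:directed} applies it to directed networks, and Section~\ref{sec:undirected} treats undirected ones. We close with some open questions.

\section{The Main Tool: An Index of Detours}
\label{sec:index}

A second shortest path can be taken to differ from $P$ in a single detour. We store about $n^2$ walks as candidates for that detour. The danger is that one failure destroys most of them. To prevent this, a node gets heavier when many stored walks use it, and only light walks are stored. A detour that has become too heavy is likely to contain a node sampled according to the weights. There will be only $\Otilde(\sqrt n)$ sampled nodes, so a query can afford to run Dijkstra's algorithm from each of them.

\paragraph{Finding Light Walks.}
We need a subroutine for restricted shortest paths. Fast approximation algorithms for this problem are given in~\cite{ABK,Ashvinkumar}. We require exact lengths and a compact output, but can tolerate a logarithmic excess in weight, so we include a proof. It combines scaling and Lagrangian relaxation with clipped labels like those used for battery constraints~\cite{DKTZ}.

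\begin{lemma}
\label{lem:light}
Let $H$ be a directed network with at most $n$ nodes, integer lengths in $[0,nW]$, and a root $r$ without entering links. Give the other nodes positive integer weights $\nu$, and let $b$ be a positive integer. The weight of a walk is the sum over its non-root nodes, with multiplicity. For a fixed $\rho=O(\log N)$, one can compute in time $\Otilde(|V(H)|+|E(H)|)$ walks $Q(y)$ from $r$ to some of the nodes $y$ such that:
\begin{enumerate}[(i)]
\item Every $Q(y)$ has weight at most $\rho b$.
\item If $D$ is an $r$-$y$ path of weight at most $b$, then $Q(y)$ exists and $\ell(Q(y))\le\ell(D)$.
\item The walks are given by a rooted tree whose vertices are labeled with nodes of $H$, each label occurring $O(\log N)$ times. $Q(y)$ is the label sequence from the root to a designated vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Compute a tree of minimum-weight paths from $r$. Delete all nodes that cannot be reached with weight at most $b$, and let $Q(y)$ be the tree path to $y$. Every remaining node has $\nu(y)\le b$. Let $d(y)$ be the minimum length of an $r$-$y$ path of weight at most $b$, and write $\phi(y)=\ell(Q(y))$. We maintain
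\[
\phi(y)\le d(y)+\Delta\qquad\text{for all }y,
\]
starting with the least power of two $\Delta\ge n^2W$. Each round halves $\Delta$. After the round with $\Delta=1$, integrality gives~(ii).

In a round, put $\varepsilon=\Delta/(2b)$. Run Dijkstra's algorithm from $L(r)=0$, where a link $(x,y)$ offers $y$ the label
\[
\max\{\phi(y)-\Delta,\ L(x)+\ell(x,y)+\varepsilon\nu(y)\}.
\]
An offer is never below $L(x)$, so nodes are settled in nondecreasing order. Hence the final label $L(y)$ is at most the offer of every entering link. It equals the offer from the parent of $y$ in the resulting tree $T$.

Let $D$ attain $d(y)$. Its prefix ending in any node $x$ has length at least $d(x)\ge\phi(x)-\Delta$. By induction along $D$, the label $L(x)$ is therefore at most the length of this prefix plus $\varepsilon$ times its weight. In particular, $L(y)\le d(y)+\Delta/2$.

It remains to find a light walk of length at most $L(y)$. Let $h(y)$ be the weight of the path $T[r,y]$, and call $\lfloor h(y)/(2b)\rfloor$ the \emph{band} of $y$. If $y$ is in band $0$ or $1$, its new walk is $T[r,y]$. This has weight below $4b$ and length at most $L(y)$. If $y$ is in band $i\ge2$, let $a$ be its last ancestor in a band at most $i-2$. Then $2b<h(y)-h(a)<5b$. The new walk is the old $Q(a)$ followed by $T[a,y]$. Since $\phi(a)\le L(a)+\Delta$, its length is at most
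\[
\big(L(a)+\Delta\big)+\big(L(y)-L(a)-\varepsilon\cdot2b\big)=L(y).
\]
Each of the $O(\log N)$ rounds adds at most $5b$ to the maximum weight, which proves~(i).

For~(iii), make for every $i\ge1$ a copy of the subforest of $T-r$ induced by bands $i-1$ and $i$. Attach each top vertex of the copy below the old designated vertex of its parent in $T$. A node in band $i$ now designates its vertex in copy $\max\{i,1\}$. This represents the new walks and adds at most two vertices per label and round.
\end{proof}

\paragraph{Detailed Construction.}
A detour must avoid the link that $P$ takes out of its first node, and this link is not known in advance. We therefore split every node into several sources. Number the nodes from $0$ to $n-1$. A \emph{source} is a triple $\sigma=(v,\beta,\xi)$ of a node, a bit position, and a bit. There are $O(n\log n)$ sources. The network $G_\sigma$ arises from $G$ by deleting the links that enter $v$ and the links $(v,w)$ for which bit $\beta$ of $w$ differs from $\xi$. A \emph{$\sigma$-walk} is a walk $Q$ in $G_\sigma$ that starts in $v$. We write $V(Q)$ for the set of its nodes other than $v$.

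The index consists of a set $X$ of \emph{blocked} nodes, a set $Y$ of \emph{sampled} nodes, and \emph{entries} $(\sigma,y,Q)$, where $Q$ is a $\sigma$-walk ending in $y\ne v$. An entry is either live or dead. Live entries satisfy $V(Q)\cap X=\emptyset$. There is at most one for each pair $(\sigma,y)$, and an array holds its length $\len(\sigma,y)$, or $\infty$ if there is none. The index \emph{covers} a $\sigma$-path $D$ if
\[
V(D)\cap(X\cup Y)\ne\emptyset\quad\text{or}\quad \len(\sigma,y)\le\ell(D[v,y])\ \text{ for all }y\in V(D).
\]

Let $\deg(y)$ be one plus the number of links of $G$ incident to $y$, and put $\vol(S)=\sum_{y\in S}\deg(y)$. The \emph{load} of a node $x$ is the sum of $\deg(y)$ over all entries $(\sigma,y,Q)$, live or dead, with $x\in V(Q)$. It measures the work caused by blocking $x$. We set the parameters as
\[
K=\lceil\sqrt n\,\rceil,\qquad \tau=K\cdot\vol(V)=O(m\sqrt n),\qquad \kappa=2\rho+2,
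\]
and let $\gamma$ be a sufficiently large constant.

Entries are recomputed in a \emph{local network} $H(\sigma,S)$, where $S\subseteq V\setminus(X\cup\{v\})$. It consists of $G_\sigma[S]$ and a new root. The link from the root to $y\in S$ has length
\[
\min\{\len(\sigma,w)+\ell(w,y) : (w,y)\in E(G_\sigma),\ w\notin S\},
\]
with the convention $\len(\sigma,v)=0$. The link is omitted if this value exceeds $nW$. A walk from the root stands for a $\sigma$-walk of the same length, obtained by prepending the walk of the minimizing node $w$. If $w\ne v$, we call the entry of $w$ the \emph{parent}. The local network can be built in time $O(\vol(S))$.

Algorithm~\ref{alg:repair} blocks a set $X'$ and repairs the index. The \emph{initial repair} starts without entries, with $X=F$ and $Y=X'=\emptyset$. It uses $B_\sigma=V\setminus(X\cup\{v\})$ in line~\ref{line:broken}. Note that the nodes of $S\setminus B_\sigma$ take part in the search but keep their old entries. Only destroyed entries are replaced, so only they add load.

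\begin{algorithm}[t]
\caption{Repair after blocking $X'$.}
\label{alg:repair}
$X\gets X\cup X'$, and kill every live entry whose set $V(Q)$ meets $X'$\;
for each $\sigma$, let $B_\sigma$ be the set of unblocked end nodes of its entries just killed\label{line:broken}\;
$Y'\gets\emptyset$, and $\nu(x)\gets1$ for all $x\in V$\;
\ForAll{sources $\sigma$ with $B_\sigma\ne\emptyset$}{
 $S\gets B_\sigma\cup\{y:\text{there is a live entry }(\sigma,y,Q)\text{ with }V(Q)\cap Y'\neq\emptyset\}$\label{line:S}\;
 apply Lemma~\ref{lem:light} to $H(\sigma,S)$ with weights $\nu$ and budget $2n$\;
 create a live entry for every $y\in B_\sigma$ that received a walk\;
 choose at most one $y\in B_\sigma$, each with probability $\deg(y)/\tau$\label{line:choose}\;
 \If{the chosen node has a new entry $(\sigma,y,Q)$}{
  abort if $\nu(V(Q))>\kappa n$\;
  make $\lceil\gamma\kappa\ln N\rceil$ independent draws, each adding at most one node to $Y'$, namely $x\in V(Q)$ with probability $\nu(x)/(\kappa n)$\;
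  double $\nu(x)$ for all $x\in V(Q)$\;
 }
}
$Y\gets Y\cup Y'$\;
\end{algorithm}

\paragraph{Analysis.}
We first show that heavy sets are hit by the sample.

\begin{lemma}
\label{lem:hit}
Let $Z\subseteq V$ be fixed before a repair. With probability at least $1-N^{-\gamma}$, after every iteration of the loop we have $\nu(Z)\le2n$ or $Z\cap Y'\ne\emptyset$.
\end{lemma}

\begin{proof}
If a doubling step increases $\nu(Z)$ by $\delta$, its draws miss $Z$ with probability at most $(1-\delta/(\kappa n))^{\gamma\kappa\ln N}\le N^{-\gamma\delta/n}$. Hence
\[
\mathbf 1[Z\cap Y'=\emptyset]\cdot N^{\gamma(\nu(Z)-|Z|)/n}
\]
is a nonnegative supermartingale with initial value $1$. If the claim fails, it exceeds $N^\gamma$. Stop it when this first happens and apply Markov's inequality.
\end{proof}

\begin{lemma}
\label{lem:cover}
Let $D$ be a $\sigma$-path fixed before a repair. Suppose that the repair is initial or that the index covers $D$ beforehand. Except with probability $N^{-\gamma}$, the repair aborts or the index covers $D$ afterwards.
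\end{lemma}

\begin{proof}
We may assume that $V(D)$ avoids the final sets $X$ and $Y$. By Lemma~\ref{lem:hit}, we then have $\nu(V(D))\le2n$ throughout the repair. Consider $y\in V(D)$. If $y\notin B_\sigma$, the repair is not initial and the old entry of $y$ survives, so the required inequality still holds.

If $y\in B_\sigma$, let $w$ be the last node of $D[v,y]$ outside the set $S$ used for $\sigma$. Either $w=v$ or its old entry survives. In both cases, $\len(\sigma,w)\le\ell(D[v,w])$. The remainder of $D[v,y]$ thus gives a path from the root to $y$ in $H(\sigma,S)$. It has length at most $\ell(D[v,y])$ and weight at most $2n$. By Lemma~\ref{lem:light}, the new entry of $y$ is no longer.
\end{proof}

\begin{lemma}
\label{lem:cost}
Consider a sequence of $O(\log n)$ repairs that starts with an initial one. W.h.p., none of them aborts and all loads stay $O(\tau\log^2N)$. Moreover, a repair with $J=\sum_\sigma\vol(B_\sigma)$ samples $\Otilde(1+J/\tau)$ nodes and takes time $\Otilde(J+(1+|X'|)\tau)$.
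\end{lemma}

\begin{proof}
\emph{No abort.} Apply Lemma~\ref{lem:hit} to the set $V(Q)$ of each of the polynomially many entries that exist before the repair. A parent entry avoids $Y'$ when it is used, by line~\ref{line:S}. Its node set therefore has weight at most $2n$. The local part of a new walk has weight at most $2\rho n$, so $\nu(V(Q))\le\kappa n$ for every new entry.

\emph{Loads.} Fix a node $x$. Let $\tau p_\sigma$ be the load that the new entries of $\sigma$ add to $x$. Let $I_\sigma$ indicate that the entry chosen in line~\ref{line:choose} contains $x$. Conditioned on everything before that choice, $I_\sigma=1$ has probability $p_\sigma$. Since $1-p/2\le e^{-p/2}$, the product $\prod_\sigma e^{p_\sigma/2}2^{-I_\sigma}$ has expectation at most $1$. With probability $1-N^{-\gamma}$, we thus have
\[
\sum_\sigma p_\sigma\le 2\ln2\cdot\sum_\sigma I_\sigma+2\gamma\ln N .
\]
Whenever $I_\sigma=1$, the weight $\nu(x)$ is at most $\kappa n$ and is doubled. Hence $\sum_\sigma I_\sigma\le1+\log_2(\kappa n)$. Each repair adds $O(\tau\log N)$ to the load of $x$.

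\emph{Samples.} Source $\sigma$ chooses a node with probability $\vol(B_\sigma)/\tau$, independently of the other sources. By Chernoff's bound, there are $O(J/\tau+\log N)$ choices. Each adds $\Otilde(1)$ nodes to $Y'$.

\emph{Time.} We do not write out the walks. We keep the tree that Lemma~\ref{lem:light} returned for each source and repair. An entry points to its designated vertex and to its parent entry, and it has a list of its children. Within a tree, we order the entries depth-first, so that those at or below any vertex form an interval. For each node $x$, we keep a list of the $\Otilde(n)$ tree vertices labeled $x$.

An entry contains $x$ if and only if its local part or its parent does. We can therefore find all such entries by scanning the intervals of the listed vertices and then following the lists of children, skipping entries already visited. An entry lies in $O(\log N)$ of these intervals and contributes at least $1$ to $\load(x)$. The search takes time $\Otilde(n+\load(x))=\Otilde(\tau)$.

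We run this search for every node of $X'$ and for every node added to $Y'$. This yields the sets $B_\sigma$ and $S$. The sets $S$ have total volume at most $J+|Y'|\cdot\Otilde(\tau)=\Otilde(J+\tau)$, which bounds the time for Lemma~\ref{lem:light}. Finally, a chosen walk consists of $O(\log n)$ local parts with at most $2\rho n$ nodes each. It can be traversed in time $\Otilde(n)$.
\end{proof}

\paragraph{Scheduling the Repairs.}
We divide the updates into \emph{epochs} of $K$ updates each. An epoch begins with a fresh initial repair. It has $J=\Otilde(mn)=\Otilde(K\tau)$, so it takes time $\Otilde(K\tau)$ and samples $\Otilde(K)$ nodes. Every node that fails or recovers during the epoch is then blocked. Let $U$ be the set of these nodes.

For the $j$-th update of the epoch, let $2^i$ be the largest power of two dividing $j$. We roll the index back to its state after update $j-2^i$. Then we run one repair whose set $X'$ consists of the nodes of the last $2^i$ updates. With a log of memory writes, undoing a repair costs no more than performing it.

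The current index always results from the initial repair and one repair for each $1$-bit of $j$, so Lemma~\ref{lem:cost} applies. A repair for $2^i$ updates has $J\le\sum_{x\in X'}\load(x)=\Otilde(2^i\tau)$. It takes time $\Otilde(2^i\tau)$, samples $\Otilde(2^i)$ nodes, and occurs at most $K/2^i$ times per epoch. An epoch thus costs $\Otilde(K\tau)$, which proves Clause~(i) of Theorem~\ref{thm:oracle}.

At all times, $F\subseteq X\subseteq F\cup U$. The set of \emph{hubs} $C=(U\cup Y)\setminus F$ has size $\Otilde(K)$. A path in $G-F$ without hubs avoids $X\cup Y$.

\paragraph{Query Algorithm.}
Let $P=(v_0,\dots,v_q)$ be the query path and $e_i=(v_i,v_{i+1})$. Write $\pre(i)=\ell(P[v_0,v_i])$ and $\suf(j)=\ell(P[v_j,v_q])$. Let $d'$ denote distances in $G'=G-F-E(P)$. For each $i<q$, we compute the minimum $\val(i)$ of the following values.
\begin{enumerate}[(a)]
\item For every hub $c$: \ $\pre(i)+d'(v_i,c)+\min_{j>i}\big(d'(c,v_j)+\suf(j)\big)$.
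\item For every multiple $l$ of $K$ with $i<l\le q$: \ $\pre(i)+\min_{j\ge l}\big(d'(v_i,v_j)+\suf(j)\big)$.
\item For every $j$ with $i<j\le\min\{q,i+K\}$ and every source $\sigma$ of $v_i$ with $e_i\notin E(G_\sigma)$: \ $\pre(i)+\len(\sigma,v_j)+\suf(j)$.
\end{enumerate}
Each hub needs two runs of Dijkstra's algorithm and a pass over $P$ for the suffix minima. Each $l$ needs one backward run from the nodes $v_j$ with $j\ge l$, started at the values $\suf(j)$. Part~(c) takes $O(nK\log n)$ lookups. The total is $\Otilde(m\sqrt n)$.

\begin{lemma}
\label{lem:query}
Every finite $\val(i)$ is the length of an $s$-$t$ walk in $G-F-e_i$. W.h.p., $\val(i)$ is at most the length of every $s$-$t$ path in $G-F$ that leaves $P$ at $v_i$.
\end{lemma}

\begin{proof}
Each value describes a prefix of $P$ ending in $v_i$, a middle part, and a suffix of $P$ starting after $v_i$. In (a) and (b), the middle part lies in $G'$. In (c), it lies in $G_\sigma$ and avoids $F$, because $F\subseteq X$. This proves the first claim.

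For the second, fix a shortest path $Z$ among those that leave $P$ at $v_i$. Let $D$ be its part from $v_i$ to the next node $v_j$ on $P$. We have $j>i$ since $Z$ is simple, and $D$ lies in $G'$. As $P$ is a shortest path,
\[
\pre(i)+\ell(D)+\suf(j)\le\ell(Z).
\]
If $D$ contains a hub, then (a) gives a value at most the left side. If $j>i+K$, then (b) does. Otherwise, choose a bit position in which the second node of $D$ differs from $v_{i+1}$. This gives a source $\sigma$ such that $D$ is a $\sigma$-path and $e_i\notin E(G_\sigma)$. Both $D$ and $\sigma$ depend only on $G$, $F$, $P$, and $i$. By Lemma~\ref{lem:cover}, applied to each repair behind the current index, $D$ is covered w.h.p. It avoids $X\cup Y$, so $\len(\sigma,v_j)\le\ell(D)$ and (c) applies.
\end{proof}

An $s$-$t$ walk that avoids $e_i$ contains a path that leaves $P$ at $v_i$ or earlier. Hence the least $i$ with $\val(i)\le\Lambda$ gives the node required in Clause~(ii), and $\min_i\val(i)$ is the length of a second shortest path.

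For a fixed sequence of operations, a union bound over polynomially many events in $N$ completes the proof of Theorem~\ref{thm:oracle}. The operations may also depend on earlier answers. Correct answers are unique, so up to its first error such an execution coincides with the sequence determined by the correct answers.

\section{Listing Paths in Directed Networks}
\label{sec:directed}

For a threshold $\lambda$, call an $s$-$t$ path \emph{short} if its length is at most $\lambda$. It suffices to solve the following \emph{threshold task}: output $k$ distinct short paths, or all of them if there are fewer.

Indeed, the threshold $nW$ settles the case that $G$ has fewer than $k$ paths from $s$ to $t$. Otherwise, binary search finds the least integer $\lambda^*$ that admits $k$ short paths. The run for $\lambda^*-1$ lists all $k'<k$ paths shorter than $\lambda^*$. The run for $\lambda^*$ supplies at least $k-k'$ paths of length exactly $\lambda^*$. Altogether, there are $O(\log N)$ runs.

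\paragraph{From Prefixes to Failures.}
A \emph{stem} is a prefix $R$ of a short path. Let $a$ be its last node. To continue $R$, one must avoid all its other nodes. Failing each of them would take up to $n$ updates per path. We fail only the set $F(R)$ of nodes $z\ne a$ at which some short path leaves $R$.

\begin{lemma}
\label{lem:stem}
The $a$-$t$ paths of length at most $\lambda-\ell(R)$ in $G-F(R)$ are exactly those that complete $R$ to a short path.
\end{lemma}

\begin{proof}
A completion avoids $V(R)\setminus\{a\}$ and hence $F(R)$. Conversely, let $Z$ be such a path in $G-F(R)$, and suppose that it meets $R$ outside $a$. Let $z$ be the last node of $Z$ on $R$. Then $z\ne a$, and also $z\ne t$. The concatenation of $R[s,z]$ and $Z[z,t]$ is simple and short, and it leaves $R$ at $z$. Thus $z\in F(R)$, a contradiction.
\end{proof}

\paragraph{The Algorithm.}
If there is a short path, we explore stems depth-first, starting with $R=(s)$. Whenever a stem $R$ is explored, the data structure of Theorem~\ref{thm:oracle} holds the failure set $F(R)$.

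We compute a shortest $a$-$t$ path $P$ in $G-F(R)$ and query it with $\Lambda=\lambda-\ell(R)$. By Lemma~\ref{lem:stem}, $P$ completes $R$, and the query returns the first node $z$ at which another completion leaves $P$. If there is no such node, we output $R$ followed by $P$.

Otherwise, let $R'$ be $R$ followed by $P[a,z]$. One backward run of Dijkstra's algorithm from $t$ in $G-V(R')$ finds all links that extend $R'$ to a stem. There are at least two. The resulting stems partition the short paths with prefix $R$. By the choice of $z$, each of them has the failure set $F(R)\cup\{z\}$. We let $z$ fail, explore the new stems, and then let $z$ recover.

\paragraph{Running Time.}
Call a stem \emph{pending} if it has been created but not yet explored. We stop as soon as the output paths and pending stems together number at least $k$. No pending stem is a prefix of another or of an output path. We can therefore reach $k$ distinct short paths by completing pending stems, with one run of Dijkstra's algorithm each.

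Every exploration outputs a path or increases the count. Hence there are $O(k)$ explorations. Each uses one query, at most two updates, and $\Otilde(m)$ further time. With the preprocessing, this gives $\Otilde(mn+km\sqrt n)$ and proves Theorem~\ref{thm:directed}.

\section{Listing Paths in Undirected Networks}
\label{sec:undirected}

We again solve the threshold task. In an undirected network, one can quickly discard every link that lies on no short path. We use the following result; see also~\cite{BDGLPR}.

\begin{theorem}[Suurballe and Tarjan~\cite{ST}]
\label{thm:ST}
Consider a directed network with nonnegative lengths and a root. In near-linear time, one can compute for every node the minimum total length of two link-disjoint paths from the root to it. The algorithm also yields a subnetwork of in-degree at most two that contains an optimal pair for every node that has one. Any such pair can be reported in time linear in its size.
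\end{theorem}

\begin{lemma}
\label{lem:kernel}
Let $H$ be an undirected network with at most $n$ nodes, and let $a\ne t$. Write $g(e)$ for the minimum length of an $a$-$t$ path through the link $e$. In time $\Otilde(n+|E(H)|)$, one can compute all values $g(e)$ and a set $E_0$ of at most $2n$ links with the following property. Every finite $g(e)$ is attained by a path within $E_0\cup\{e\}$, and this path can be reported in time $O(n)$.
\end{lemma}

\begin{proof}
Replace each node $x$ by a directed link $(x^-,x^+)$ of length $0$. Replace each link $e=\{x,y\}$ by $(x^+,y^-)$ and $(y^+,x^-)$, both of length $\ell(e)$. Add a sink for $e$ with links of length $0$ from $x^+$ and $y^+$. Finally, add a root with links of length $0$ to $a^-$ and $t^-$.

Two link-disjoint paths from the root to the sink of $e$ correspond to two node-disjoint paths in $H$ from $\{a,t\}$ to $\{x,y\}$. Together with $e$, they form an $a$-$t$ path, and every $a$-$t$ path through $e$ arises in this way. Apply Theorem~\ref{thm:ST}. Let $E_0$ consist of the links of $H$ for which $(x^+,y^-)$ or $(y^+,x^-)$ is in the returned subnetwork. Each node $x^-$ has in-degree at most two there, so $|E_0|\le2n$.
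\end{proof}

\paragraph{The Algorithm.}
An \emph{instance} consists of a stem $R$ ending in $a$ and a subnetwork $H$ that avoids $V(R)\setminus\{a\}$. Its \emph{solutions} are the $a$-$t$ paths in $H$ of length at most $\lambda-\ell(R)$. If there is a short path, we start with $R=(s)$ and $H=G$ and explore instances depth-first.

To explore an instance, apply Lemma~\ref{lem:kernel} and keep only the links with $g(e)\le\lambda-\ell(R)$. Call the result the \emph{kernel}. It has the same solutions, and each of its links lies on one. Every kernel link $e\notin E_0$ gives a solution whose only link outside $E_0$ is $e$. These solutions are distinct. If there are at least $k$ such links, we report $k$ of their paths, each preceded by $R$, as the entire answer in time $O(kn)$. Otherwise, an instance with $\mu$ solutions has a kernel with at most
\begin{equation}
\label{eq:kernel}
2n+\min\{k,\mu\}
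\end{equation}
links.

While $a\ne t$ has exactly one kernel link, we append that link to $R$, delete $a$, and move to the other endpoint. Every remaining link still lies on a solution. If we reach $t$, we output $R$. Otherwise, the current end node has at least two links, and each starts a solution. We split these links into two nonempty halves of nearly equal size. For each half, we create an instance from the kernel by deleting the other half. The two instances partition the solutions.

As before, we stop when the output paths and pending instances number $k$. Each pending instance is then completed by Dijkstra's algorithm in its own subnetwork.

\paragraph{Running Time.}
There are $O(k)$ instances. Along a branch of the recursion, each end node is split at most $\lceil\log_2n\rceil$ times. The depth is therefore at most $h=n\lceil\log_2 n\rceil$. The first instance takes time $\Otilde(m)$. Any other instance is explored or completed in time near-linear in the bound~\eqref{eq:kernel} for its parent.

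The terms $2n$ add up to $O(kn)$. It remains to sum $\min\{k,\mu\}$ over the instances that were split. If the recursion below an instance has finished, all its solutions have been output. Each output path is counted by at most $h$ such instances, so they contribute at most $kh$. The unfinished ones lie on a single branch and also contribute at most $kh$. The threshold task thus takes time $\Otilde(m+kn)$. The binary search of Section~\ref{sec:directed} now proves Theorem~\ref{thm:undirected}.

\section{Open Questions}

Our bound for undirected networks is near-optimal for explicit output. We do not know whether the directed one is optimal for $k>\sqrt n$.
\begin{itemize}
\item Can the $k$ shortest simple paths of a directed network be listed in time $\Otilde(mn+km)$? Our queries spend one pair of shortest path computations on each hub, while fewer hubs would make the repairs more expensive.
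\item Do the same bounds hold for real lengths? We use integrality in Lemma~\ref{lem:light} and in the search for the threshold.
\item Can the index be made deterministic?
\item Can an implicit representation of the $k$ shortest simple paths of an undirected network be computed in time $\Otilde(m+k)$, as is possible for walks~\cite{Eppstein}?
\end{itemize}

\end{document}
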